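\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}\newcommand{\f}{\varphi}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Cutoff for gradient interfaces]{Hydrodynamic limit and cutoff for the Gibbs sampler of gradient interfaces in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat-bath dynamics of a real-valued interface above a box of side $L$ in $\Z^d$, whose gradients interact through an even, uniformly convex potential. Cutoff is known in dimension one and for the planar Gaussian free field, two cases where the mean height solves a closed linear equation. We prove cutoff for every such potential in every dimension $d\ge2$. For initial heights bounded by $L$, it occurs at time $L^2\log L/(2\pi^2\fm\fa)$, where the mobility $\fm$ and the stiffness $\fa$ are given by variational formulas. The main step is a hydrodynamic limit for this non-gradient dynamics, which holds at polynomially small amplitudes and can be restarted from its own output.

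\medskip\noindent
{\bf MSC 2020 subject classifications}: Primary 60J25; Secondary 60K35, 82C24.\\
{\bf Keywords}: {\it Mixing time; Cutoff; Gibbs sampler; Gradient interface; Hydrodynamic limit}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A simple way to sample a random height function is to redraw its heights one at a time, each according to its conditional law given its neighbours. The adjacent walk on the simplex is a chain of this type, and it is among the few continuous-state chains whose mixing time is known to first order. The sharp results on such interface dynamics rest on an algebraic coincidence: the generator maps linear functions to linear functions. For random surfaces this fails in general as soon as the interaction is not Gaussian. The purpose of this article is to show that cutoff persists, and to locate it.

\subsection{The model}

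Fix $d\ge2$ and an even function $V\in C^2(\R)$ such that $V(0)=0$ and
\[0<c_-\le V''\le c_+<\infty\;.\]
Let $\Lambda=\{1,\dots,L-1\}^d$. A configuration $\f\in\R^\Lambda$ is extended by $0$ to $\Z^d$. For an edge $e=(x,x+e_i)$ write $\nabla_e\f=\nabla_i\f_x=\f_{x+e_i}-\f_x$. The Gibbs measure is
\[\mu(d\f)\propto e^{-H(\f)}d\f\;,\qquad H(\f)=\sum_eV(\nabla_e\f)\;.\]
Let $E_x$ be the conditional expectation given all heights but $\f_x$, and set $D_x=1-E_x$. The Gibbs sampler has generator $\cL=-\sum_{x\in\Lambda}D_x$: every height is redrawn at rate one. Let $P_t^\f$ be its law at time $t$ when started from $\f$. The state space is unbounded, so the initial heights have to be restricted. For $\alpha\in(0,1]$ we set
\[t^{L,\alpha}_{\rm mix}(\eps)=\inf\Big\{t\ge0:\ \sup_{\|\f\|_\infty\le L^\alpha}\|P_t^\f-\mu\|_{\rm TV}\le\eps\Big\}\;.\]

\subsection{Existing results}

In dimension one, Randall and Winkler \cite{RW} found the order of the mixing time of the adjacent walk. Caputo, Labb\'e and Lacoin proved cutoff for this walk \cite{CLL1}, and then for a large class of convex potentials \cite{CLL2}, at time $L^2\log L/\pi^2$. Labb\'e and Petit \cite{LP} treated a biased adjacent walk, and obtained their lower bound from a hydrodynamic limit. They point out that this method is not suited to symmetric models, whose hydrodynamic and mixing time scales differ.

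In dimension two, Ganguly and Gheissari \cite{GG} proved cutoff at time $2L^2\log L/\pi^2$ for the Gaussian potential. For the symmetric exclusion process, which also has linear eigenfunctions, cutoff on tori of any dimension was recently obtained in \cite{Chen,HKS}.

Two general results apply to the measure $\mu$. Salez \cite{Sal} proved a cutoff criterion for non-negatively curved diffusions, a class that contains the Langevin dynamics of $\mu$. Neither this curvature bound nor the local Poincar\'e inequality required in \cite{PS} is known for the Gibbs sampler. Ascolani, Lavenant and Zanella \cite{ALZ} proved an entropy contraction for log-concave Gibbs samplers. It gives an upper bound of order $L^2\log L$, without the constant. To our knowledge, cutoff was open for every non-Gaussian potential in every dimension $d\ge2$.

\subsection{Main results}

Call a function \emph{local} if it depends on finitely many heights and is unchanged when a constant is added to all of them. Let $\tau_xg(\f)=g(\f_{x+\cdot})$ and $\partial_y=\partial/\partial\f_y$. By a theorem of Funaki and Spohn \cite{FS}, there is a unique translation-ergodic gradient Gibbs measure $\nu$ on $\Z^d$ with square-integrable, centred gradients. The \emph{mobility} and the \emph{stiffness} are
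\begin{align}
\fm&=\inf_g\ \nu\Big[\Big(D_0\Big(\f_0+\sum_x\tau_xg\Big)\Big)^2\Big]\;,\label{eq:m}\\
\fa&=\inf_\chi\ \nu\Big[\sum_{i=1}^dV''(\nabla_i\f_0)\big(\mathbf 1_{i=1}+\tau_{e_i}\chi-\chi\big)^2+\sum_y(\partial_y\chi)^2\Big]\;.\label{eq:a}
\end{align}
Here $g$ ranges over local Lipschitz functions. The function $\chi$ ranges over the space $\mathbb W$ of elements of $L^2(\nu)$ whose weak derivatives satisfy $\sum_y\nu[(\partial_y\chi)^2]<\infty$. We check in Section \ref{sec:coef} that both constants are positive.

\begin{thm}\label{th:main}
For every $d\ge2$, $\alpha\in(0,1]$ and $\eps\in(0,1)$,
\[t^{L,\alpha}_{\rm mix}(\eps)\sim\frac{d-2+2\alpha}{2d\,\pi^2\,\fm\,\fa}\;L^2\log L\;,\qquad L\to\infty\;.\]
\end{thm}

For $V(u)=u^2/2$ one has $\fm=1/(2d)$ and $\fa=1$, which gives back the constant of \cite{GG}. We do not determine the cutoff window, and the proof does not cover potentials that are convex but not uniformly so.

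\subsubsection*{The hydrodynamic limit.}
From now on, $\f(t)$ denotes the process at time $L^2t$. For $k\in\{1,\dots,L-1\}^d$ let
\[\psi_k(x)=\Big(\frac2L\Big)^{d/2}\prod_i\sin\frac{\pi k_ix_i}L\;,\quad \lambda_k=4L^2\sum_i\sin^2\frac{\pi k_i}{2L}\;,\quad Y_k=\frac1L\sum_{x\in\Lambda}\psi_k(x)\f_x\;.\]
The $\psi_k$ are orthonormal in $\ell^2(\Lambda)$, and $\sum_e(\nabla_e\f)^2=\sum_k\lambda_kY_k^2$. The first mode is of order $1$ at equilibrium and of order $L^{d/2}$ for a macroscopic profile. We keep only the modes with $k\in\mathcal K=\{1,\dots,K\}^d$, where $K=\lfloor\log L\rfloor$, and set
\[Y=(Y_k)_{k\in\mathcal K}\;,\qquad \Gamma={\rm diag}(\fm\fa\lambda_k)_{k\in\mathcal K}\;,\qquad |c|_s^2=\sum_{k\in\mathcal K}\lambda_k^sc_k^2\;,\qquad |c|=|c|_0\;.\]
We write $Y(t)$ for $Y(\f(t))$. The matrix $e^{-t\Gamma}$ is the semigroup of the heat equation $\partial_tu=\fm\fa\Delta u$ in these coordinates.

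\begin{thm}\label{th:hydro}
Fix $M\ge1$ and $\delta,\eta\in(0,1)$. There is a constant $C$ such that the following holds for $L$ large enough. Let $A\in[L^\eta,L^{d/2-\eta}]$, and start the process from a probability measure $\sigma\le e^{MA^2}\mu$. Then there are deterministic times $t_1,\dots,t_K\in[1,2]$ and disjoint events $G_1,\dots,G_K$, with $G_j$ determined by the path up to time $t_j$, such that:
\begin{enumerate}
\item[(i)] $\sum_j\P_\sigma(G_j)\ge1-C/K^2$;
\item[(ii)] on $G_j$, we have $|Y(t_j)-e^{-t_j\Gamma}Y(0)|_1\le\delta A$;
\item[(iii)] $\P_\sigma(G_j\cap\{\f(t_j)\in\cdot\})\le\exp(c_+|Y|_1^2+\delta^2A^2)\,\mu$.
\end{enumerate}
\end{thm}

Property (ii) is a hydrodynamic limit whose error is small \emph{relative to the amplitude}. Property (iii) says that the output satisfies the hypothesis again, at the new amplitude. By (i), the theorem can be applied of order $\log L$ times in a row. This bridges the two time scales, and no rate of homogenization is needed.

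\subsubsection*{The upper bound.}
Entropy contraction brings the amplitude below $L^{d/2-1+\alpha-\eta}$ in time $O(\eta\log L)$. Theorem \ref{th:hydro} then brings it down to $L^\eta$ at the sharp rate, and entropy contraction concludes.

\subsubsection*{The lower bound.}
We start from the equilibrium measure shifted along the first mode. This mode remains dominant under the iteration, so its decay can be followed until it reaches $L^\eta$.

\medskip
Several ideas are borrowed. Correcting the slow modes by local functions is Varadhan's non-gradient method \cite{Var,KL}, and a Green--Kubo formula for the mobility of an interface was proposed by Spohn \cite{Spo}. The constant $\fa$ comes from the homogenization of the Helffer--Sj\"ostrand equation \cite{HS,NS,GOS}. Splitting the entropy into slow and fast parts follows the two-scale approach of \cite{GOVW}. The new points are the restarting scheme and the non-gradient estimate for a massless field (Proposition \ref{pr:mob}), which we derive from Bochner's identity.

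Section \ref{sec:prop} gathers preliminary estimates. Sections \ref{sec:up} and \ref{sec:low} deduce Theorem \ref{th:main} from Theorem \ref{th:hydro}. Section \ref{sec:coef} is about $\fm$ and $\fa$, and Section \ref{sec:hydro} proves Theorem \ref{th:hydro}.

\section{Some properties of the model}\label{sec:prop}

Unless otherwise indicated, $c$ and $C$ are positive constants that depend only on $d$ and $V$. Factors $L^{o(1)}$ may depend on all parameters that are fixed as $L\to\infty$. For a finite set $Q\subset\Z^d$, let $\partial Q$ be its outer boundary and let $E_Q$ be the conditional expectation given the heights outside $Q$. We set
\[\cL_Q=-\sum_{x\in Q}D_x\;,\qquad \cE_Q(h)=\sum_{x\in Q}\|D_xh\|^2\;,\qquad \cE=\cE_\Lambda\;,\]
where the norm is that of $L^2(\mu)$ or $L^2(\nu)$ according to the context.

\subsection{The monotone coupling}

Let $\Lip_yF$ be the Lipschitz constant of $F$ in the variable $\f_y$.

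\begin{lem}\label{lem:coupling}
Two copies of the dynamics in $Q$, possibly with different boundary conditions, can be coupled with common clocks so that their distance in $\ell^\infty(Q\cup\partial Q)$ never increases. Moreover
\[\max_y\Lip_y(e^{t\cL_Q}F)\le e^{2dt}\max_y\Lip_yF\;.\]
If $F$ is local and Lipschitz, then so are $e^{t\cL_Q}F$, $E_QF$ and $(E_QF^2)^{1/2}$.
\end{lem}

\begin{proof}
Since $V$ is convex, raising a neighbour of $x$ multiplies the conditional density of $\f_x$ by a non-decreasing function. The quantiles of $\f_x$ are therefore non-decreasing in the neighbouring heights, and they commute with the addition of a constant. Use the same quantile in both copies. After an update at $x$, the discrepancy at $x$ is at most the largest discrepancy at a neighbour. So the $\ell^\infty$ distance does not increase, and the mean $\ell^1$ distance grows at rate at most $2d$. Letting $t\to\infty$ gives a coupling of the two conditional Gibbs measures with the same $\ell^\infty$ bound, whence the last claims.
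\end{proof}

\subsection{Functional inequalities}

We say that $J=(J_e(\f))_e$ \emph{represents} $F$ if the derivative of $F$ in any direction $\beta$ equals $\sum_eJ_e\nabla_e\beta$. The Hessian of $H$ dominates $c_-$ times the Dirichlet Laplacian. The Bakry--\'Emery criterion \cite{BGL} and the exponential inequality of Bobkov and G\"otze \cite{BG} thus give, for every $Q$,
\begin{equation}\label{eq:BL}
E_Q(F-E_QF)^2\le C\,E_Q\sum_eJ_e^2\;,\qquad E_Q\,e^{F-E_QF}\le E_Q\exp\Big(C\sum_eJ_e^2\Big)\;.
\end{equation}
In particular $E_x(D_xF)^2\le CE_x(\partial_xF)^2$. If $\sum_eJ_e^2\le v$, then $F-\mu(F)$ is sub-Gaussian with variance proxy $Cv$. In that case the entropy inequality gives, for every probability density $f$,
\begin{equation}\label{eq:entin}
\mu\big(f\,(F-\mu(F))^2\big)\le Cv\,(1+\Ent f)\;,\qquad \Ent f=\mu(f\log f)\;.
\end{equation}
As $V$ is even, odd functions of $\f$ are centred under $\mu$. Hence the variables $\nabla_e\f$ and $\sqrt{\lambda_k}\,Y_k$ are uniformly sub-Gaussian. The Green function of $\Lambda$ is $O(\log L)$, so that also $\mu(\|\f\|_\infty^2)\le C\log^2L$.

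We use the following result of Ascolani, Lavenant and Zanella \cite{ALZ}. Let $\varrho\propto e^{-U}$ be a probability measure on $\R^N$ with $b/\kappa\le\Hess U\le b$. Then every density $f$ satisfies
\begin{equation}\label{eq:ALZ}
\Ent_\varrho f\le\kappa\sum_{x=1}^N\varrho(\Ent_xf)\;,
\end{equation}
where $\Ent_x$ is the entropy under the conditional law of the coordinate $x$. Linearising \eqref{eq:ALZ} gives the Poincar\'e inequality $\|h-E_Qh\|^2\le C_Q\cE_Q(h)$. Set $I(f)=L^2\sum_x\mu(\Ent_xf)$, and let $f_t$ be the density of $\f(t)$. By Jensen's inequality and \eqref{eq:ALZ},
\begin{equation}\label{eq:diss}
\frac d{dt}\Ent f_t\le-I(f_t)\le-c\Ent f_t\;.
\end{equation}

\subsection{Local equilibrium}

\begin{lem}\label{lem:loc}
Let $w$ be a continuous local function of at most quadratic growth. Let $(a_x)_{x\in\Lambda}$ be non-negative weights with $\sum a_x\le1$ and $\max a_x\le L^{-d+o(1)}$. Assume that $|\nabla a|\le L^{-d-1+o(1)}$ at distance more than $\sqrt L$ from $\partial\Lambda$. Then
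\[\sum_xa_x\,\mu(\tau_xw)=\nu(w)\sum_xa_x+o(1)\;.\]
\end{lem}

\begin{proof}
Up to an error $L^{-1/2+o(1)}$, the weights are constant on disjoint cubes of side $\lfloor\sqrt L\rfloor$ lying at distance at least $\sqrt L$ from $\partial\Lambda$. Take any sequence of such cubes, and average over each of them the translates of the law of $\nabla\f$. The resulting measures have uniformly sub-Gaussian marginals. Every limit point is a translation-invariant gradient Gibbs measure. By \eqref{eq:BL}, the mean gradient in a cube of side $R$ has second moment $O(R^{-d})$ under this limit. All its ergodic components therefore have zero slope, and they equal $\nu$ by uniqueness.
\end{proof}

\subsection{The density is governed by the slow modes}

\begin{lem}\label{lem:tame}
For every probability density $f$ with finite entropy,
\[\mu\Big(f\,\big(\log f-c_+|Y|_1^2-CK^{d+2}\big)_+\Big)\le CK^{-2}I(f)+1\;.\]
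\end{lem}

\begin{proof}
Let $Z=Y+\xi/K$, where $\xi$ is an independent standard Gaussian vector, and let $\varrho$ be the density of $\xi/K$. Let $p_f$ and $p_1$ be the densities of $Z$ when $\f$ has law $f\mu$ and $\mu$, and set $F=p_f/p_1$.

Under $\mu$, the conditional law of $\f$ given $Z$ has potential $H+K^2|Y-Z|^2/2$. Its Hessian lies between $c(K/L)^2$ and $C$, because $\lambda_k\ge4K^2$ for $k\notin\mathcal K$. Under $f\mu$, the conditional law has density $f/F(Z)$ with respect to the former. We apply \eqref{eq:ALZ} given $Z$ and average over $Z$. By the chain rule, additional conditioning on $Z$ can only decrease the mean single-site relative entropies, since $Z$ is generated from $\f$ in the same way under both measures. Thus
\[\E\big[(\log f-\log F(Z))_+\big]\le CK^{-2}I(f)+1\;,\]
where $\f$ has law $f\mu$.

It remains to bound $F$. We have $p_f\le\varrho(0)$. Given $z$, let $h=L\sum_kz_k\psi_k$. A change of variables gives $p_1(z)=\mu(\varrho(Y)e^{H(\f)-H(\f+h)})$. Since $\mu(\partial_xH)=0$, Jensen's inequality yields
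\[\log p_1(z)\ge\log\varrho(0)-\tfrac12K^2\mu(|Y|^2)-\tfrac12c_+|z|_1^2\;.\]
The average of $\log F(Z)$ over $\xi$ is therefore at most $c_+|Y|_1^2+CK^{d+2}$.
\end{proof}

\section{The upper bound}\label{sec:up}

Set
\[D=\frac d2-1+\alpha\;,\qquad\gamma=d\pi^2\fm\fa\;.\]
In our time units, Theorem \ref{th:main} locates the cutoff at $\gamma^{-1}D\log L$. The smallest entry $\gamma_L$ of $\Gamma$ tends to $\gamma$. In this section and the next we admit Theorem \ref{th:hydro}, and we fix two small numbers $\eta,\zeta>0$.

Let $M=c_++2$, and let $\mathcal P(A)$ be the set of probability measures $\sigma\le e^{MA^2}\mu$ supported by $\{|Y|_1\le A\}$.

\subsection{First step}

We show that, uniformly over $\|\f(0)\|_\infty\le L^\alpha$, the law at time $2+C\eta\log L$ is within $o(1)$ in total variation of an element of $\mathcal P(L^{D-\eta})$.

Condition on the event that every clock rings before time $1$, which has probability $1-o(1)$. This event involves only the clocks. Coupling with a stationary copy by Lemma \ref{lem:coupling}, we get $\E\|\f(t)\|_\infty^2\le CL^{2\alpha}$ for all $t$. Consequently
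\[\E|Y(t)|_1^2\le CK^2L^{2D}\;.\]

Given the clocks, order the sites according to their last update before time $1$. Each final height has, given the past, a Lebesgue density bounded by $C$. So $\f(1)$ has a Lebesgue density bounded by $C^{|\Lambda|}$. We also have $\E H(\f(1))\le L^C$ and $\int e^{-H}\le C^{|\Lambda|}$. Hence $\Ent f_1\le L^C$.

By Lemma \ref{lem:tame} and \eqref{eq:diss}, for $t\ge1$,
\[\frac d{dt}\Ent f_t\le-cK^2\big(\Ent f_t-CK^2L^{2D}\big)\;.\]
As $K^2\gg\log L$, this gives $\Ent f_2\le L^{2D+o(1)}$. By \eqref{eq:diss} again, the entropy is at most $L^{2D-3\eta}$ after a further time $C\eta\log L$. At that time, Markov's inequality and \eqref{eq:entin} show that $\log f_t\le A^2$ and $|Y|_1\le A$ with probability $1-o(1)$, where $A=L^{D-\eta}$. Conditioning on this event proves the claim.

\subsection{Second step}

Let $\sigma\in\mathcal P(A)$ with $L^\eta\le A\le L^{D-\eta}$, and apply Theorem \ref{th:hydro}. Discard the events $G_j$ of probability less than $1/L$. On each of the others,
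\[|Y(t_j)|_1\le A_j:=(e^{-\gamma_Lt_j}+\delta)A\;.\]
By (iii), the law of $\f(t_j)$ given $G_j$ has density at most $L\exp(c_+A_j^2+\delta^2A^2)$. Since $A_j\ge\delta A$, it belongs to $\mathcal P(A_j)$. We choose $\delta$ so small that $A_j\le e^{-(\gamma-\zeta)t_j}A$ for $L$ large.

Using the Markov property, we repeat the construction from each of these conditional laws, and stop when the amplitude falls below $L^\eta$. This produces a tree of depth $O(\log L)$, and the total discarded probability is $O(K^{-2}\log L)=o(1)$. Each leaf carries a deterministic elapsed time, at most $(\gamma-\zeta)^{-1}D\log L+2$, and a law of entropy at most $ML^{2\eta}$. By \eqref{eq:diss} and Pinsker's inequality, such a law is within $o(1)$ of $\mu$ after a further time $C\eta\log L$.

The distance to equilibrium is convex in the initial law and non-increasing in time. It is therefore $o(1)$ at time
\[\Big(\frac D{\gamma-\zeta}+C\eta\Big)\log L+4\;.\]
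Letting $\eta,\zeta\to0$ gives the upper bound of Theorem \ref{th:main}.

\section{The lower bound}\label{sec:low}

Let $\mathbf1=(1,\dots,1)$ and $y=\sqrt{\lambda_{\mathbf1}}\,Y_{\mathbf1}$, and let $Y'$ be the vector of the other modes. We now take $M=8c_++2$. Let $\mathcal Q(A)$ be the set of probability measures $\sigma\le e^{MA^2}\mu$ supported by
\[\{A\le y\le2A\;,\ |Y'|_1\le y\}\;.\]

\subsection{The initial condition}

Let $A_0=\frac12L^{D-\eta}$ and $h=\frac32A_0L\lambda_{\mathbf1}^{-1/2}\psi_{\mathbf1}$. Then $y(h)=\frac32A_0$ and $\|h\|_\infty\le CL^{\alpha-\eta}$. If $\f$ has law $\mu$, the density of $\f+h$, evaluated at the point $\f+h$, is
\[e^{H(\f+h)-H(\f)}\le\exp\Big(\sum_xh_x\partial_xH(\f)+\tfrac98c_+A_0^2\Big)\;.\]
The sum is centred, with variance at most $CA_0^2$. So with probability $1-o(1)$ the density is at most $e^{2c_+A_0^2}$, and also $|Y(\f)|_1\le A_0/2$ and $\|\f+h\|_\infty\le L^\alpha$. Conditioning on these events gives a measure $\sigma_0\in\mathcal Q(A_0)$ supported by $\{\|\f\|_\infty\le L^\alpha\}$.

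\subsection{The iteration}

Let $\sigma\in\mathcal Q(A)$ with $L^\eta\le A\le L^{D-\eta}$, and apply Theorem \ref{th:hydro}. Let $\gamma_L'$ be the second smallest entry of $\Gamma$; it tends to $\gamma+3\pi^2\fm\fa$. On $G_j$,
\[|y(t_j)-e^{-\gamma_Lt_j}y(0)|\le\delta A\le\delta y(0)\;,\qquad |Y'(t_j)|_1\le(e^{-\gamma'_Lt_j}+\delta)\,y(0)\;.\]
For $\delta$ small enough and $L$ large, this implies
\begin{equation}\label{eq:ratio}
|Y'(t_j)|_1\le y(t_j)\;,\qquad e^{-(\gamma+\zeta)t_j}\le\frac{y(t_j)}{y(0)}\le e^{-\gamma/2}\;.
\end{equation}
It also implies $y(t_j)\in[A',4A']$, where $A'=(e^{-\gamma_Lt_j}-\delta)A\ge\delta A$.

Split $G_j$ according to whether $y(t_j)\le2A'$, and discard the pieces of probability less than $1/L$. By (iii), the conditional law of $\f(t_j)$ on each remaining piece belongs to $\mathcal Q(A')$ or to $\mathcal Q(2A')$.

Iterate from $\sigma_0$, and stop when the parameter $A$ falls below $L^\eta$. By \eqref{eq:ratio}, the parameter never exceeds $2A_0$ and the tree has depth $O(\log L)$. The discarded probability is again $o(1)$. At each leaf we have $cL^\eta\le y\le2L^\eta$, so the elapsed time is at least
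\[T=\frac{(D-2\eta)\log L-\log4}{\gamma+\zeta}\;.\]
The elapsed times of the leaves form a deterministic set of size at most $(2K)^{O(\log L)}=\exp(L^{o(1)})$.

Consider the event that $y(t)\ge cL^\eta$ for some $t$ in this set. It has probability $1-o(1)$ under $\P_{\sigma_0}$. It has probability $o(1)$ under $\P_\mu$, by a union bound, since $y$ is sub-Gaussian. It depends only on the path after time $T$. So the law of $\f(T)$ under $\P_{\sigma_0}$ is at distance $1-o(1)$ from $\mu$. By convexity the same holds for some deterministic initial condition with $\|\f\|_\infty\le L^\alpha$. Letting $\eta,\zeta\to0$ completes the proof of Theorem \ref{th:main}. \qed

\section{The mobility and the stiffness}\label{sec:coef}

In this section all norms and scalar products are those of $L^2(\nu)$, and $\cL$ stands for $-\sum_{x\in\Z^d}D_x$ acting on local functions.

\subsection{The mobility}

Set $\theta=D_0\f_0$, so that $\cL\f_0=-\theta$, and set $Dg=D_0\sum_x\tau_xg$. Then $\fm=\inf_g\|\theta+Dg\|^2$. Let $\omega_*$ be the element of minimal norm in the closure of the affine space $\{\theta+Dg\}$. It satisfies
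\begin{equation}\label{eq:omega}
E_0\omega_*=0\;,\qquad\langle\omega_*,\theta\rangle=\fm\;,\qquad\|\theta+Dg-\omega_*\|^2=\|\theta+Dg\|^2-\fm\;.
\end{equation}
Integration by parts gives $\langle\theta+Dg,\partial_0H\rangle=1+\sum_y\nu(\partial_yg)=1$, because $g$ is unchanged by the addition of a constant. Hence $\fm>0$.

For a function $r$ with $E_Qr=0$, define $\|r\|_{-1,Q}=\sup_h\langle r,h\rangle/\cE_Q(h)^{1/2}$. The next result says that, up to a corrector, the drift $-\theta$ may be replaced by $\fm$ times the force $-\partial_0H$.

\begin{prop}\label{pr:mob}
For every $\eps>0$ there are a cube $Q$, a probability vector $p$ on $Q$ and a local Lipschitz function $g$ such that
\[r=\sum_xp_x\tau_x(\theta-\fm\,\partial_0H)-\cL g\]
satisfies $E_Qr=0$ and $|Q|\,\|r\|_{-1,Q}^2\le\eps^2$.
\end{prop}

\begin{proof}
\textbf{Step 1: smoothing a test function.} Let $Q$ be a cube and let $h\in L^2(\nu)$ satisfy $\cE_Q(h)\le|Q|$. Set $\delta_x=-\partial_x+\partial_xH$, and let $\mathcal A=\sum_{x\in Q}\delta_x\partial_x$ be the Langevin operator in $Q$, with the outside heights frozen. For $S\ge1$ define
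\[v=(1+S\mathcal A)^{-1}h\;,\qquad w=h-v=S\mathcal Av\;.\]
Let $\kappa_x=\partial_xv$ for $x\in Q$, and $\kappa_x=0$ elsewhere. We have the identities
\begin{gather*}
\|\mathcal Av\|^2=\sum_{x,y\in Q}\|\partial_y\kappa_x\|^2+\sum_e\nu\big(V''(\nabla_e\f)(\nabla_e\kappa)^2\big)\;,\\
\|\delta_x\kappa_x\|^2=\|\partial_x\kappa_x\|^2+\nu(\partial_x^2H\,\kappa_x^2)\;.
\end{gather*}
The first is Bochner's identity. Both hold for smooth compactly supported functions, which form a core for $\mathcal A$. Since $E_x\delta_x\kappa_x=0$, they give
\[\sum_x\|\kappa_x\|^2+S\|\mathcal Av\|^2=\langle h,\mathcal Av\rangle=\sum_{x\in Q}\langle D_xh,\delta_x\kappa_x\rangle\le C|Q|^{1/2}\Big(\|\mathcal Av\|^2+\sum_x\|\kappa_x\|^2\Big)^{1/2}.\]
The left-hand side is thus at most $C|Q|$. Using also the single-site Poincar\'e inequality, we obtain
\begin{equation}\label{eq:smooth}
\begin{gathered}
\sum_x\|\kappa_x\|^2+\cE_Q(v)+\cE_Q(w)\le C|Q|\;,\qquad\|w\|^2\le CS|Q|\;,\\
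\sum_{x\in Q}\|\partial_x\kappa_x\|^2+\sum_e\|\nabla_e\kappa\|^2\le C|Q|/S\;.
\end{gathered}
\end{equation}

\textbf{Step 2: the smooth part.} The derivative of $v-(E_x\kappa_x)\f_x$ in $\f_x$ is $D_x\kappa_x$. Two applications of the single-site Poincar\'e inequality give $\|D_xv-(E_x\kappa_x)\tau_x\theta\|\le C\|\partial_x\kappa_x\|$. Let $q=E_0(\omega_*\theta)$. This function belongs to $L^2(\nu)$, since $E_0\theta^2\le C$, and its mean is $\fm$. By \eqref{eq:smooth},
\[\sum_{x\in Q}\langle\tau_x\omega_*,v\rangle=\sum_x\langle\tau_xq,\kappa_x\rangle+O(|Q|S^{-1/2})\;.\]
Replace $\kappa$ by its spatial average over cubes of radius $R$. By \eqref{eq:smooth}, this costs $O(RS^{-1/2}|Q|)$ when the side of $Q$ exceeds $R$. Now transfer the average onto $q$. By the mean ergodic theorem, the average of $q$ tends to $\fm$ in $L^2$ as $R\to\infty$. Finally $\nu(\kappa_x)=\langle\partial_xH,v\rangle$. Choosing $R$ and then $S$ large, we obtain for all large $Q$
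\begin{equation}\label{eq:vpart}
\Big|\sum_{x\in Q}\langle\tau_x(\omega_*-\fm\,\partial_0H),v\rangle\Big|\le\eps|Q|\;.
\end{equation}
The number $S$ is fixed from now on.

\textbf{Step 3: the corrector.} For a cube $B$ and $T\ge1$, set
\[\Phi=\sum_{x\in B}\f_x\;,\qquad U=e^{T\cL_B}\Phi\;,\qquad g_0=\frac{U-\Phi}{|B|}\;.\]
By Lemma \ref{lem:coupling}, $g_0$ is local and Lipschitz, and $\|D_yU\|\le Ce^{2dT}$ for all $y$. We have $\omega:=\theta+Dg_0=\omega'+\omega''$, where
\[\omega'=\frac1{|B|}\sum_{y\in B}\tau_{-y}D_yU\;,\qquad\omega''=\frac1{|B|}\sum_{y\in\partial B}\tau_{-y}D_yU\;.\]
For fixed $T$, $\|\omega''\|\to0$ as $B$ grows. Moreover $\|\omega'\|^2\le\cE_B(U)/|B|$.

Take any local Lipschitz $g'$ and let $G'=\sum_{x\in B}\tau_xg'$. By the spectral theorem and \eqref{eq:BL},
\begin{align*}
\cE_B(U)^{1/2}&\le\cE_B(\Phi+G')^{1/2}+T^{-1/2}\|G'-E_BG'\|\\
&\le|B|^{1/2}\big(\|\theta+Dg'\|+o(1)+C_{g'}T^{-1/2}\big)
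\end{align*}
as $B$ grows. In view of \eqref{eq:omega}, we can choose $T$ and then $B$ so that
\[\|\omega-\omega_*\|\le\eps\;,\qquad\|\omega''\|\le\eps\;,\qquad S/T\le\eps^2\;.\]

Let $Q^-$ be the set of sites of $Q$ at distance more than $2\,{\rm diam}(B)+4$ from $\partial Q$. The function $F=-\cL_BU/|B|$ satisfies $E_BF=0$, and $\|F\|^2\le C/(T|B|)$ by the spectral theorem. Each translate of $F$ is orthogonal to all but $C|B|$ of the others. Therefore
\begin{equation}\label{eq:smallvar}
\Big\|\sum_{x\in Q^-}\tau_xF\Big\|^2\le C|Q|/T\;.
\end{equation}

\textbf{Step 4: conclusion.} Write $X\equiv X'$ if $X-X'=\sum_{y\in Q}a_y$ with $E_ya_y=0$ and $\sum\|a_y\|^2=o(|Q|)$ as $Q$ grows. The scalar product of such a difference with $h$ or $w$ is $o(|Q|)$. Grouping the terms according to the operator $D_y$ that they contain, we find
\[\sum_{x\in Q^-}\tau_x(\theta-\fm\,\partial_0H-\cL g_0)\equiv\sum_{x\in Q}\tau_x(\omega-\fm\,\partial_0H)\;,\qquad\sum_{x\in Q}\tau_x\omega'\equiv\sum_{x\in Q^-}\tau_xF\;.\]
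We test $\sum_{x\in Q}\tau_x(\omega-\fm\,\partial_0H)$ against $h=v+w$.
\begin{itemize}
\item The contribution of $v$ is at most $C\eps|Q|$, by \eqref{eq:vpart}, \eqref{eq:smooth} and $\|\omega-\omega_*\|\le\eps$.
\item Against $w$, the term $\omega''$ contributes at most $C\eps|Q|$. The term $\omega'$ contributes at most $(C\sqrt{S/T}+o(1))|Q|$, by \eqref{eq:smooth} and \eqref{eq:smallvar}.
\item The remaining term contributes $o(|Q|)$, because $\|\sum_{x\in Q}\partial_xH\|^2\le C|\partial Q|$ by integration by parts.
\end{itemize}
The proposition follows, with $C\eps$ in place of $\eps$, by taking $Q$ large, $p$ uniform on $Q^-$ and $g=\sum_xp_x\tau_xg_0$.
\end{proof}

\subsection{The stiffness}

Let $\mathcal H$ be the Hilbert space of pairs $X=(G,N)$, with $G=(G_i)_{i\le d}$ and $N=(N_y)_{y\in\Z^d}$, normed by
\[\|X\|^2=\sum_i\nu\big(V''(\nabla_i\f_0)G_i^2\big)+\sum_y\nu(N_y^2)\;.\]
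For $\chi\in\mathbb W$ put $\mathbf d\chi=((\tau_{e_i}\chi-\chi)_i,(\partial_y\chi)_y)$. For $b\in\R^d$, let $X^b$ be the unique element of the closure of $(b,0)+\mathbf d\mathbb W$ that is orthogonal to $\mathbf d\mathbb W$. The quadratic form $\|X^b\|^2$ is invariant under the symmetries of the lattice, so it equals $\fa|b|^2$. Jensen's inequality gives $\fa\ge c_-$. Since $\langle X^b,(e_i,0)\rangle=\langle X^b,X^{e_i}\rangle$, the pair $X^b=(G,N)$ satisfies
\begin{equation}\label{eq:flux}
\nu\big((V''(\nabla_i\f_0)-\fa)\,G_i\big)=0\;.
\end{equation}

Fix a smooth non-negative function $\xi\not\equiv0$ with compact support in $(-1,1)^d$. Let $Q'=\{-\ell,\dots,\ell\}^d$, and let $p'$ be the probability vector proportional to $\xi(\cdot/\ell)$. Define
\[s_i=V'(\nabla_i\f_0)-\fa\nabla_i\f_0\;,\qquad\bar s_i=\sum_xp'_x\tau_xs_i\;,\qquad q_i=E_{Q'}\bar s_i\;.\]
The function $q_i$ is local, odd and $C^1$. Let $|dq_i|$ be its largest derivative in a direction $\beta$ with $\sum_e(\nabla_e\beta)^2\le1$, the sum being over the edges that meet $Q'$. Then $q_i$ is represented by a field $J$ on these edges with $\sum J_e^2=|dq_i|^2$.

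\begin{prop}\label{pr:stiff}
The continuous function $\vartheta=|Q'|\,|dq_i|^2$ is bounded by a constant independent of $\ell$, and $\nu(\vartheta)\to0$ as $\ell\to\infty$.
\end{prop}

\begin{proof}
Choose $\beta$, as a measurable function of the boundary condition, with $\sum(\nabla_e\beta)^2\le|Q'|$ and $\partial_\beta q_i=\sqrt\vartheta$. Shifting the integration variables by $\beta$ gives
\[\partial_\beta q_i=E_{Q'}\partial_\beta\bar s_i-\Cov_{Q'}(\bar s_i,\partial_\beta H)\;.\]
The Helffer--Sj\"ostrand representation of the covariance \cite{HS,NS} turns this into
\begin{equation}\label{eq:HS}
\sqrt\vartheta=\sum_xp'_x\,E_{Q'}\big[(V''(\nabla_i\f_x)-\fa)\nabla_iu_x\big]\;.
\end{equation}
Here $u=(u_x(\f))$ is the field that equals $\beta$ on $\partial Q'$ and minimises
\[\mathcal B(u)=E_{Q'}\Big[\sum_{x,y\in Q'}(\partial_yu_x)^2+\sum_eV''(\nabla_e\f)(\nabla_eu)^2\Big]\;.\]
We have $\mathcal B(u)\le\mathcal B(\beta)\le c_+|Q'|$ and $\max p'\le C/|Q'|$. Hence $\vartheta$ is bounded, and so is the following sequence in $\mathcal H$:
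\[X_\ell=\sum_xp'_x\,\tau_{-x}\Big((\nabla_ju_x)_j\,,\,(\mathbf 1_{x+y\in Q'}\,\partial_{x+y}u_x)_y\Big)\;.\]
Let $X=(G,N)$ be a weak limit point, and let $b=\nu(G)$. We claim that $X=X^b$. By \eqref{eq:HS} and \eqref{eq:flux}, this implies $\nu(\sqrt\vartheta)\to0$, which is enough.

Test the Euler--Lagrange equation of $u$ against the field $p'_x\tau_x\chi$, with $\chi\in\mathbb W$, and integrate with respect to $\nu$. Since $|\nabla p'|\le C/(\ell|Q'|)$, we obtain $\langle X_\ell,\mathbf d\chi\rangle=O(1/\ell)$. So $X$ is orthogonal to $\mathbf d\mathbb W$.

Next fix $R$, and let ${\rm av}_z$ denote the average over $\|z\|_\infty\le R$. The functions
\[\sum_xp'_x\,\tau_{-x}\big(u_x-{\rm av}_z\,u_{x+z}\big)\]
are bounded in $L^2(\nu)$ as $\ell\to\infty$. Let $\chi_R$ be a weak limit point along the same subsequence. For fixed $y$ and large $\ell$, these functions are weakly differentiable in $\f_y$, because $p'$ is supported far from $\partial Q'$. Translating $p'$ by a bounded vector has a negligible effect. Passing to the limit, we find that $\chi_R\in\mathbb W$ and
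\[\mathbf d\chi_R=X-{\rm av}_z\,T_zX\;,\qquad T_z(G,N)=\big(\tau_zG,(\tau_zN_{y-z})_y\big)\;.\]
The operators $T_z$ are unitary for the equivalent norm in which $V''$ is replaced by $1$. Their invariant vectors are the constant pairs $(b',0)$, by ergodicity for the first component and by square-summability for the second. The mean ergodic theorem gives $\mathbf d\chi_R\to X-(b,0)$ as $R\to\infty$. This proves the claim.
\end{proof}

\section{The hydrodynamic limit}\label{sec:hydro}

We go back to the box $\Lambda$. The proof of Theorem \ref{th:hydro} has three parts. We first turn a bound on $\|r\|_{-1,Q}$ into an inequality for arbitrary densities. We then decompose the drift of the slow modes. Finally we estimate each term along the dynamics.

\subsection{An inequality for arbitrary densities}

\begin{lem}\label{lem:flow}
Let $Q$ be a cube, and let $r$ be a local Lipschitz function with $E_Qr=0$. There is a local Lipschitz function $W\ge0$ with $\nu(W^2)\le C|Q|\,\|r\|^2_{-1,Q}$ and the following property. For every density $f$ and all real weights $(b_x)$ supported by $\{x:Q+x\subset\Lambda\}$,
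\[\Big|\mu\Big(f\sum_xb_x\tau_xr\Big)\Big|\le\cE(\sqrt f)^{1/2}\;\mu\Big(f\sum_xb_x^2\,\tau_xW^2\Big)^{1/2}\;.\]
\end{lem}

\begin{proof}
Let $u=\sqrt f$, and suppose that $E_Ba=0$ for some $B\subset\Lambda$. Then $\mu(fa)=\mu((u-E_Bu)(u+E_Bu)a)$, so that
\begin{equation}\label{eq:basic}
|\mu(fa)|\le\sqrt2\,\|u-E_Bu\|\;\mu\big(f(a^2+E_Ba^2)\big)^{1/2}\;.
\end{equation}
We may assume that $r\ne0$. Write
\[r=\sum_{y\in Q}a_y+r'\;,\qquad a_y=D_y\int_0^Te^{t\cL_Q}r\,dt\;,\qquad r'=e^{T\cL_Q}r\;.\]
By Lemma \ref{lem:coupling}, these functions are local and Lipschitz. The spectral theorem gives $\sum_y\nu(a_y^2)\le\|r\|_{-1,Q}^2$, and $\nu(r'^2)\to0$ as $T\to\infty$.

Apply \eqref{eq:basic} to $\tau_xa_y$ with $B=\{x+y\}$, and to $\tau_xr'$ with $B=Q+x$. In the second case use the Poincar\'e inequality in $Q+x$. Summing with the Cauchy--Schwarz inequality gives the result with
\[W^2=C|Q|\sum_y(a_y^2+E_ya_y^2)+C_Q(r'^2+E_Qr'^2)\]
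and $T$ large. The function $W$ is the Euclidean norm of finitely many Lipschitz functions, so it is Lipschitz.
\end{proof}

\subsection{The drift of the slow modes}

\begin{prop}\label{pr:drift}
Fix $\eps,\eta\in(0,1)$. For $L$ large enough there are functions $G,R,S:\R^\Lambda\to\R^{\mathcal K}$ such that
\[L^2\cL(Y+G)=-\Gamma Y+R+S\;.\]
They have the following properties, in which $c\in\R^{\mathcal K}$ and $C$ does not depend on $\eps$.
\begin{enumerate}
\item[(a)] Each $G_k$ is centred under $\mu$ and is represented by a field with $\sum J_e^2\le L^{-2+o(1)}$. Moreover $\Lip_xG_k\le L^{-d/2-1+o(1)}$ for all $x$.
\item[(b)] There is a non-negative quadratic form $c\mapsto W_c^2(\f)$ such that, for every density $f$,
\[\mu(f\,c\cdot R)\le\big(L^2\cE(\sqrt f)\big)^{1/2}\mu(fW_c^2)^{1/2}\;.\]
It satisfies $\mu\big((W_c^2-C\eps^2|c|^2)_+\big)\le|c|^2\exp(-L^{d-o(1)})$.
\item[(c)] We have $\mu(|S|_{-1}^4)\le L^C$, and $\mu(e^{c\cdot S})\le\exp(C\eps^2|c|_1^2)$ whenever $|c|_1\le L^{d/2-\eta/2}$.
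\end{enumerate}
\end{prop}

\begin{proof}
Take $p,g,r$ from Proposition \ref{pr:mob}. Take $p',q_i$ from Proposition \ref{pr:stiff}, with $\ell$ so large that $\nu(\vartheta)\le\eps^2$ for every $i$. Let $\Lambda'$ be the set of sites of $\Lambda$ whose distance to $\partial\Lambda$ exceeds a constant larger than the ranges of all these objects. Write $\psi=\sum_kc_k\psi_k$, extended by $0$. Inside $\Lambda$, its discrete derivatives of order $j\le2$ are bounded by $L^{-d/2-j+o(1)}|c|$. Moreover
\[\sum_x\psi_x^2=|c|^2\;,\qquad L^2\sum_e(\nabla_e\psi)^2=|c|_1^2\;.\]
Let $c\cdot G$ be $L^{-1}\sum_{x\in\Lambda'}\psi_x\tau_xg$ minus its mean. Property (a) is then clear.

Set $\tilde\psi=(\psi\mathbf1_{\Lambda'})*p$ and $\tilde\psi_i=(\mathbf1_{\Lambda'}\nabla_i\psi)*p'$. By the definition of $r$,
\[L^2\cL\,c\cdot(Y+G)=-\fm L\sum_x\psi_x\partial_xH-L\sum_{x\in\Lambda'}\psi_x\tau_xr-L\sum_x(\psi-\tilde\psi)_x\tau_x(\theta-\fm\,\partial_0H)\;.\]
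Summation by parts gives
\[\fm L\sum_x\psi_x\partial_xH=c\cdot\Gamma Y+\fm L\sum_{x,i}\nabla_i\psi_x\,\tau_xs_i\;.\]
The decomposition therefore holds with
\begin{align*}
-c\cdot R&=L\sum_{x\in\Lambda'}\psi_x\tau_xr+L\sum_x(\psi-\tilde\psi)_x\tau_x(\theta-\fm\,\partial_0H)+\fm L\sum_{x\in\Lambda',i}\nabla_i\psi_x\,\tau_x(\bar s_i-q_i)\;,\\
-c\cdot S&=\fm L\sum_{x\in\Lambda',i}\nabla_i\psi_x\,\tau_xq_i+\fm L\sum_{x,i}(\nabla_i\psi-\tilde\psi_i)_x\,\tau_xs_i\;.
\end{align*}

\emph{Proof of (b).} Lemma \ref{lem:flow} applies to each sum in $c\cdot R$. This gives the first inequality, with $W_c^2$ a sum of boundedly many terms of the form $C\sum_xb_x^2\tau_xW^2$. In the first sum $b=\psi\mathbf1_{\Lambda'}$ and $\nu(W^2)\le C\eps^2$. Its contribution to $\mu(W_c^2)$ is at most $C\eps^2|c|^2$, by Lemma \ref{lem:loc}. In the other sums the weights are bounded by $L^{-d/2-1+o(1)}|c|$; near $\partial\Lambda$ this uses that $\psi$ vanishes there. Their contribution is at most $L^{-2+o(1)}|c|^2$.

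Finally $W_c$, as a function of the gradients with their Euclidean norm, is Lipschitz with constant $L^{-d/2+o(1)}|c|$. The second inequality follows from Gaussian concentration.

\emph{Proof of (c).} Both sums in $c\cdot S$ are odd in $\f$, hence centred. The moment bound follows from \eqref{eq:BL}. In the second sum, the squares of the coefficients add up to at most $L^{-1+o(1)}|c|^2$, the main contribution coming from the boundary layer. This sum is thus sub-Gaussian with variance proxy $o(|c|_1^2)$.

For the first sum, fix $i$, let $b=L\mathbf1_{\Lambda'}\nabla_i\psi$, and let $F=\sum_xb_x\tau_xq_i$. By the Cauchy--Schwarz inequality, $F$ is represented by a field with $\sum J_e^2\le C\sum_xb_x^2\tau_x\vartheta$. As $\vartheta$ is bounded and continuous, there is a local Lipschitz function $\vartheta'\ge\vartheta$ with $\nu(\vartheta')\le2\eps^2$. Apply \eqref{eq:BL} twice. For any constant $C_0$,
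\[\log\mu(e^{\pm C_0F})\le\log\mu\Big(\exp\Big(C\sum_xb_x^2\tau_x\vartheta'\Big)\Big)\le C\sum_xb_x^2\,\mu(\tau_x\vartheta')+C_\eps\sum_xb_x^4\;.\]
The first term is at most $C\eps^2|c|_1^2$ by Lemma \ref{lem:loc}. The second is at most $L^{-d+o(1)}|c|_1^4=o(|c|_1^2)$. H\"older's inequality concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:hydro}}

We apply Proposition \ref{pr:drift}, with $\eps$ to be chosen small in terms of $M$ and $\delta$. We shall use repeatedly that $\P_\sigma\le e^{MA^2}\P_\mu$, that $\Ent f_t\le MA^2$, and that $L^\eta\le A\le L^{d/2-\eta}$. The unit sphere of a Euclidean norm on $\R^{\mathcal K}$ has a $\frac12$-net with $5^{K^d}=\exp(L^{o(1)})$ points.

Let $\mathcal M$ be the martingale part of $(Y+G)(\f(t))$. Duhamel's formula gives $Y(t)-e^{-t\Gamma}Y(0)=w^R(t)+w^S(t)+w^0(t)$, where
\begin{gather*}
w^R(t)=\int_0^te^{-(t-s)\Gamma}R(\f(s))\,ds\;,\qquad w^S(t)=\int_0^te^{-(t-s)\Gamma}S(\f(s))\,ds\;,\\
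w^0(t)=e^{-t\Gamma}G(\f(0))-G(\f(t))+\int_0^te^{-(t-s)\Gamma}\big(\Gamma G(\f(s))\,ds+d\mathcal M_s\big)\;.
\end{gather*}

\textbf{The term $w^0$.} By (a) and \eqref{eq:entin}, $\E_\sigma G_k(\f(s))^2\le A^2L^{-2+o(1)}$. By (a) again, the bracket of $\mathcal M_k$ grows at rate at most $L^{-d+o(1)}\sum_x(1+\tau_x\theta^2)$. By \eqref{eq:entin}, applied to the Lipschitz function $(\sum_x\tau_x\theta^2)^{1/2}$, this rate has expectation at most $L^{o(1)}$. So for $t\le2$,
\begin{equation}\label{eq:w0}
\E_\sigma|w^0(t)|_1^2\le L^{o(1)}(1+A^2L^{-2})\le A^2L^{-\eta}\;.
\end{equation}

\textbf{The term $w^R$.} Fix $t\le2$ and a vector $v$ with $|v|_{-1}=1$. Set $c_s=(A/\eps)e^{-(t-s)\Gamma}v$, so that $\int_0^t|c_s|^2ds\le CA^2/\eps^2$. By (b), the potential $U_s=c_s\cdot R-W_{c_s}^2/4$ satisfies $\mu(fU_s)\le L^2\cE(\sqrt f)$ for every density $f$. The Feynman--Kac estimate \cite[Appendix 1]{KL} then gives
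\[\E_\mu\exp\int_0^tU_s(\f(s))\,ds\le1\;.\]
(Unbounded potentials are handled by truncating from above and using monotone convergence.) The second part of (b) and Markov's inequality give
\[\P_\mu\Big(\int_0^tW_{c_s}^2\,ds>CA^2\Big)\le\exp(-L^{d-o(1)})\le e^{-3MA^2}\;.\]
Hence $v\cdot w^R(t)\le CM\eps A$ outside an event of $\P_\mu$-probability $2e^{-3MA^2}$. A union bound over a net yields
\begin{equation}\label{eq:wR}
\P_\sigma\big(|w^R(t)|_1>CM\eps A\big)\le e^{-A^2}\;.
\end{equation}

\textbf{The term $w^S$.} Apply (c) to the vectors $(A/\eps)v$, with $v$ in a net of $\{|v|_1=1\}$. This gives $\mu(|S|_{-1}>CM\eps A)\le e^{-3MA^2}$. By the moment bound and the Cauchy--Schwarz inequality, for every $s$,
\[\E_\sigma\Big[|S(\f(s))|_{-1}^2\;;\ |S(\f(s))|_{-1}>CM\eps A\Big]\le L^Ce^{-MA^2/2}\;.\]
Young's convolution inequality, applied to each mode, now shows that with probability at least $1-1/L$,
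\begin{equation}\label{eq:wS}
\int_0^2|w^S(t)|_1^2\,dt\le(\fm\fa)^{-2}\int_0^2|S(\f(s))|_{-1}^2\,ds\le CM^2\eps^2A^2\;.
\end{equation}

\textbf{Conclusion.} Call a time $t\in[1,2]$ \emph{good} if
\[|Y(t)-e^{-t\Gamma}Y(0)|_1\le\delta A\qquad\text{and}\qquad\log f_t(\f(t))\le c_+|Y(t)|_1^2+\delta^2A^2\;.\]
Choose $\eps$ so that $M\eps/\delta$ is small enough. By \eqref{eq:w0}, \eqref{eq:wR}, \eqref{eq:wS}, Fubini's theorem and Markov's inequality, the first condition fails on a set of times of measure at most $1/4$, with probability at least $1-L^{-\eta/2}$.

By \eqref{eq:diss}, $\int_0^\infty I(f_t)\,dt\le MA^2$. So by Lemma \ref{lem:tame}, the set of times where the second condition fails has expected measure at most
\[\frac{CK^{-2}MA^2+1}{\delta^2A^2/2}\le\frac{CM}{\delta^2K^2}\;.\]
With probability $1-O(K^{-2})$, the good times therefore have measure at least $1/2$.

Draw $K$ independent uniform times in $[1,2]$. The probability that none of them is good is at most $O(K^{-2})+2^{-K}=O(K^{-2})$. The same bound thus holds for some deterministic choice $t_1<\dots<t_K$. Let $G_j$ be the event that $t_j$ is the first good time in this list. Properties (i), (ii) and (iii) follow from the definition of a good time. \qed

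\begin{thebibliography}{GOVW09}

\bibitem[ALZ24]{ALZ} F.~Ascolani, H.~Lavenant and G.~Zanella. Entropy contraction of the Gibbs sampler under log-concavity. arXiv:2410.00858.

\bibitem[BG99]{BG} S.~Bobkov and F.~G\"otze. Exponential integrability and transportation cost related to logarithmic Sobolev inequalities. \emph{J. Funct. Anal.} \textbf{163} (1999).

\bibitem[BGL14]{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem[Che26]{Chen} J.~P.~Chen. Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori. arXiv:2609.10304.

\bibitem[CLL20]{CLL1} P.~Caputo, C.~Labb\'e and H.~Lacoin. Mixing time of the adjacent walk on the simplex. \emph{Ann. Probab.} \textbf{48} (2020).

\bibitem[CLL22]{CLL2} P.~Caputo, C.~Labb\'e and H.~Lacoin. Spectral gap and cutoff phenomenon for the Gibbs sampler of $\nabla\varphi$ interfaces with convex potential. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{58} (2022).

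\bibitem[FS97]{FS} T.~Funaki and H.~Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.} \textbf{185} (1997).

\bibitem[GG23]{GG} S.~Ganguly and R.~Gheissari. Cutoff for the Glauber dynamics of the lattice free field. \emph{Probab. Math. Phys.} \textbf{4} (2023).

\bibitem[GOS01]{GOS} G.~Giacomin, S.~Olla and H.~Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. \emph{Ann. Probab.} \textbf{29} (2001).

\bibitem[GOVW09]{GOVW} N.~Grunewald, F.~Otto, C.~Villani and M.~Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{45} (2009).

\bibitem[HKS26]{HKS} J.~Hermon, G.~Kozma and J.~Salez. Universality of cutoff for the exclusion process. arXiv:2609.31187.

\bibitem[HS94]{HS} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} \textbf{74} (1994).

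\bibitem[KL99]{KL} C.~Kipnis and C.~Landim. \emph{Scaling limits of interacting particle systems}. Springer, 1999.

\bibitem[LP22]{LP} C.~Labb\'e and E.~Petit. Hydrodynamic limit and cutoff for the biased adjacent walk on the simplex. arXiv:2203.04008.

\bibitem[NS97]{NS} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} \textbf{183} (1997).

\bibitem[PS26]{PS} F.~Pedrotti and J.~Salez. The local product condition implies cutoff. arXiv:2607.05345.

\bibitem[RW05]{RW} D.~Randall and P.~Winkler. Mixing points on an interval. In \emph{Proceedings of ANALCO}, 2005.

\bibitem[Sal25]{Sal} J.~Salez. Cutoff for non-negatively curved diffusions. arXiv:2501.01304.

\bibitem[Spo93]{Spo} H.~Spohn. Interface motion in models with stochastic dynamics. \emph{J. Stat. Phys.} \textbf{71} (1993).

\bibitem[Var93]{Var} S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In \emph{Asymptotic problems in probability theory}, Pitman Res. Notes Math. \textbf{283}, 1993.

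\end{thebibliography}
\end{document}
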